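\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Emp}[Thm]{}
\newtheorem{Conv}{}[section]
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\bF}{\mathbf F}
\newcommand{\Gm}{\Gamma}
\newcommand{\Dt}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\rk}{\operatorname{rk}}

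\begin{document}

\title[Recovering Frobenius from $p$-ranks]
{Recovering Frobenius from $p$-ranks and a Torelli theorem for isogeny classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a curve of genus at least two is determined by the isogeny classes of the Jacobians of its \'etale coverings: up to isomorphism in characteristic zero, and up to a Frobenius twist in characteristic $p$. We deduce this from a stronger result over $\overline{\F}_p$, where the $p$-ranks of the prime-to-$p$ coverings already determine the action of Frobenius, and hence the curve. The proof compares a count of fixed points of Frobenius with a transversality theorem for theta divisors.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective curve of genus $g\geq2$ over an algebraic closure $\F$ of $\F_p$, and let $\pi(X)$ be the maximal prime-to-$p$ quotient of its fundamental group. This group depends only on $g$. The arithmetic of $X$ enters through the Frobenius attached to a model over a finite field. Trace formulas, from that of Grothendieck to the formula for Frobenius-twisted correspondences of Fujiwara and Varshavsky \cite{Va}, take Frobenius as given and compute with it.

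We study the inverse problem, which is to recover Frobenius from invariants that do not refer to a field of definition. Each open subgroup of $\pi(X)$ defines a covering $Z\to X$, and the simplest invariant of $Z$ beyond its genus is the $p$-rank $\dim H^1(Z,\F_p)$. These integers turn out to suffice.

\begin{ThmA}
Let $X,X^*$ be smooth projective connected curves of genus at least two over $\F$, and let $\varphi:\pi(X)\to\pi(X^*)$ be an isomorphism of profinite groups. Assume that coverings which correspond under $\varphi$ have equal $p$-ranks. Then, up to an inner automorphism, $\varphi$ is induced by a unique isomorphism of schemes $X\to X^*$.
\end{ThmA}

The isomorphism need not be $\F$-linear, since a Frobenius twist changes neither the group nor the $p$-ranks. The $p$-rank is invariant under isogenies over $\F$, so Theorem A can be applied to all reductions of a curve over an arbitrary field. In characteristic zero we let $\pi(X)$ be the full \'etale fundamental group.

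\begin{ThmB}
Let $X,X^*$ be smooth projective connected curves of genus at least two over an algebraically closed field $k$, and let $\varphi:\pi(X)\to\pi(X^*)$ be an isomorphism of profinite groups. Assume that coverings which correspond under $\varphi$ have isogenous Jacobians.

(a) If $k$ has characteristic zero, then, up to an inner automorphism, $\varphi$ is induced by a unique isomorphism $X\to X^*$ over $k$.

(b) If $k$ has characteristic $p$, then either $X^*\cong X^{(p^n)}$ for some $n\in\Z$, or $X$ and $X^*$ come from Galois conjugate curves over $\F$.
\end{ThmB}

The isogenies are not assumed to be compatible with $\varphi$, with the polarizations, or with each other.

When $\varphi$ is assumed to commute with Frobenius, the conclusion of Theorem A is a theorem of Sa\"idi and Tamagawa \cite{ST}, which builds on \cite{Ta1,Mo} and which we use in the last step. Without a Galois action, Raynaud \cite{Ra2}, Pop--Sa\"idi \cite{PS} and, in general, Tamagawa \cite{Ta3} proved that only finitely many curves over $\F$ have a given full fundamental group. Tamagawa conjectured that there is only one, up to isomorphism of schemes, and proved the analogue for punctured lines (see \cite{Ta2,Ya}). For projective curves over $\F$ this conjecture follows from Theorem A (Corollary \ref{C:full}).

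Over finite fields, Booher and Voloch \cite{BV} recover a curve from the $L$-functions of its abelian coverings. This uses isogeny classes over specified finite fields. Voloch \cite{Vo} conjectured that complex curves can be recovered from the isogeny classes of their Prym varieties. Theorem B proves this in the form in which all \'etale coverings are used. We do not obtain the sharper forms in which only Galois or abelian coverings are used. Nor do we settle whether the fundamental group alone determines a curve with transcendental moduli.

Our starting point, as in \cite{Ra2,PS,Ta3}, is Raynaud's theta divisor $\Theta$. The $p$-ranks tell us whether \emph{some multiple} of a torsion point of the Jacobian lies on $\Theta$. The difficulty is that a point of large order has so many multiples that this condition may carry no information.

We overcome it by two observations. First, if $y$ is rational over a finite field and $x+y\in\Theta$, then $y$ satisfies one equation for each Galois conjugate of $x$. The number of such $y$ therefore measures the degree of $x$. Secondly, Jacobians of non-abelian coverings contain high powers $B^n$ of a single abelian variety. The group of rational points of $B^n$ is much larger than its exponent, so the unknown multiple has little effect on the count. This lets us compare the Galois actions coming from $X$ and from $X^*$, one step at a time, along a $\Z_\ell$-extension. The geometric input is that the equations are independent after we pass to a suitable covering of $\ell$-power degree.

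In Section 1 we state this transversality theorem and derive the general position results that we need. Section 2 contains the proofs of Theorems A and B, granting transversality. In Section 3 we show that a semistable bundle of slope $g-1$ acquires a theta divisor on a covering of $\ell$-power degree. In Section 4 we use this to prove the transversality theorem.

\section*{Notation and conventions}

\begin{Conv}
Outside Subsection \ref{SS:appl}, a \emph{curve} is a smooth projective connected curve of genus at least two over $\F$. A \emph{covering} is connected and finite \'etale, with Galois closure of degree prime to $p$. We let $\ell\neq p$ be a prime. An \emph{$\ell$-covering} is a covering whose Galois closure has $\ell$-power degree; it is a tower of cyclic coverings.

We write $J_X=\Pic^0(X)$ additively, and $F\otimes x$ denotes the twist of a bundle $F$ by $x\in J_X$. Pullbacks of bundles and of points of Jacobians are usually denoted by the same letters. For a torsion abelian group $A$, we denote by $A'$ its prime-to-$p$ part. A \emph{unit} is an element of $\prod_{\lambda\neq p}\Z_\lambda^\times$; units act on $A'$.
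\end{Conv}

\begin{Conv}\label{E:bounded}
We use the following standard facts about bounded families of closed subsets of an abelian variety.

(a) The Lang--Weil estimates \cite{LW} hold uniformly in such a family, and the finite members of the family have bounded cardinality.

(b) Any intersection of translates of a fixed closed subset is the intersection of a bounded number of them. Indeed, the translates are cut out by forms of a fixed degree.

(c) A member of dimension $s$ of a bounded family in $B^n$ has $O(|H|^s)$ points in $H^n$, for every finite subset $H\subset B$. This follows by induction on $s$, by projecting each component to a factor on which it is not constant.
\end{Conv}

\section{Basic constructions}

\subsection{Theta divisors}

\begin{Emp}
Let $F$ be a vector bundle of slope $g-1$ on a curve $X$. Locally on $J_X$, the cohomology of $F\otimes x$ is computed by a square matrix. Its determinant defines a closed subscheme $\Theta(F)\subset J_X$, whose points are those $x$ with $H^0(F\otimes x)\neq0$. Either $\Theta(F)=J_X$, or $\Theta(F)$ is a divisor algebraically equivalent to $\rk F$ times the principal polarization. In the second case we say that $F$ \emph{has a theta divisor}.
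\end{Emp}

\begin{Emp}\label{E:B}
{\bf Raynaud's bundle} (see \cite{Ra1}). Put $\cB=\Fr_*\cO_X/\cO_X$, where $\Fr$ is the absolute Frobenius, and $\Theta_X=\Theta(\cB)$. The bundle $\cB$ has rank $p-1$ and slope $g-1$, and it commutes with \'etale pullback. It is stable by a theorem of Joshi \cite{Jo}.

If $\cB\otimes x\cong\cB$, then $x=0$. Indeed, determinants give $(p-1)x=0$, and $\cB$ remains simple on the cyclic covering defined by $x$.

For a line bundle $L$ of order prime to $p$, the exact sequence
\[
0\to L\to\Fr_*L^p\to\cB\otimes L\to0
\]
shows that $\Fr:H^1(L)\to H^1(L^p)$ is bijective if and only if $L\notin\Theta_X$.
\end{Emp}

\begin{Def}
(a) A bundle on $X$ is \emph{admissible} if it has slope $g-1$ and its pullback to every $\ell$-covering is stable.

(b) A set of $\ell$-coverings of $X$ is \emph{large} if there is an $\ell$-covering $X_0\to X$ with the following property. For every $\ell$-covering $X_1\to X_0$ and every Zariski dense subgroup $\La\cong\Q_\ell/\Z_\ell$ of $J_{X_1}$, the set contains the cyclic covering of $X_1$ defined by $\La[\ell^m]$ for all sufficiently large $m$.
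\end{Def}

A line in the rational Tate module gives a dense $\La$ unless it lies in one of countably many proper subspaces. Hence finitely many large sets have a common member. This remains true for large sets attached to two curves whose groups $\pi$ have been identified.

The next theorem will be proved in Section \ref{S:trans}.

\begin{Thm}\label{T:trans}
Let $\cF$ be a finite set of admissible bundles on $X$, and let $R\geq1$. The following holds for a large set of $\ell$-coverings $X'\to X$.

Let $r\leq R$, let $F_1,\dots,F_r\in\cF$, and let $x_1,\dots,x_r:P\to J_X$ be morphisms from a smooth variety. Define a closed subscheme $I\subset P\times J_{X'}$ by the conditions
\[
v+x_j(z)\in\Theta(F_j|_{X'}),\qquad j=1,\dots,r.
\]
If $z\in P(\F)$ and the bundles $F_j\otimes x_j(z)$ are pairwise non-isomorphic on $X'$, then near $(z,0)$ the scheme $I$ is either empty or normal of codimension $r$.
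\end{Thm}

\subsection{Torsion points}

\begin{Lem}[Boxall \cite{Bo}]\label{L:boxall}
Let $V$ be a closed subset of an abelian variety $A$ over $\F$. The closure of $V\cap A[\ell^\infty]$ is a finite union of translates of abelian subvarieties.
\end{Lem}

\begin{proof}
We may assume that $V$ is irreducible, that $V\cap A[\ell^\infty]$ is dense in it, and, passing to a quotient, that no non-zero point stabilizes $V$. Choose a finite field over which $V$ and all points of $A[\ell^2]$ are defined. Every non-rational $z\in A[\ell^\infty]$ then has a conjugate $z+t$ with $0\neq t\in A[\ell]$. Thus almost all points of $V\cap A[\ell^\infty]$ lie in the proper closed subset $\bigcup_t V\cap(V-t)$, and $V$ is a point.
\end{proof}

\begin{Cor}\label{C:boxall}
(a) Let $U\subset A$ and $U^*\subset A^*$ be dense open subsets of abelian varieties over $\F$, and identify $A[\ell^\infty]$ with $A^*[\ell^\infty]$ by any group isomorphism. There is $v\in U\cap A[\ell^\infty]$ such that $cv\in U^*$ for every unit $c$.

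(b) Let $D\subsetneq A$ be closed, and let $\La\cong\Q_\ell/\Z_\ell$ be dense in $A$. The number of $\chi\in\La$ with $L+\chi\in D$ is bounded independently of the geometric point $L$ of $A$.
\end{Cor}

\begin{proof}
(a) By the lemma, the points to be avoided lie in finitely many proper subgroups. These cannot cover a divisible group.

(b) We use the automatic uniformity argument of Hrushovski and Scanlon (see \cite{Sc}). Let $\Sigma$ be the set of such $\chi$, and assume that it is non-empty. By \ref{E:bounded}(b), there are $\chi_1,\dots,\chi_s\in\Sigma$, with $s$ fixed, such that $\bigcap_{\chi\in\Sigma}(D-\chi)=\bigcap_i(D-\chi_i)$. Then
\[
\Sigma=\Big\{\chi\in\La\ \Big|\ \emptyset\neq\bigcap_i(D-\chi_i)\subset D-\chi\Big\}.
\]
This condition on $(\chi_1,\dots,\chi_s,\chi)$ is constructible and independent of $L$. By the lemma, it defines a finite Boolean combination of cosets in $\La^{s+1}$. Every proper subgroup of $\La$ is finite, so the fibers of this set over $\La^s$ are of bounded size or cofinite. As $\La$ is dense, $\Sigma$ is not cofinite.
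\end{proof}

Given a finite field $\F_q$, put $K_a=\F_{q^{\ell^a}}$ and $K_\infty=\bigcup_aK_a$.

\begin{Lem}\label{L:tower}
Let $A$ be an abelian variety over $K_\infty$. For each prime $\lambda\neq\ell$, including $\lambda=p$, the $\lambda$-primary part of $A(K_\infty)$ is finite. The $\ell$-primary part of $A(K_a)$ has order $O(\ell^{2a\dim A})$. The points of $A(K_\infty)$ of order prime to a given integer are Zariski dense.
\end{Lem}

\begin{proof}
We may assume that $A$ is defined over $\F_q$. Then $|A(K_a)|=\prod(1-\alpha^{\ell^a})$, where the eigenvalues $\alpha$ of Frobenius are not roots of unity. At a place not above $\ell$, the valuation of $1-\alpha^{\ell^a}$ is constant once it is positive. At a place above $\ell$, it is zero or eventually grows by the valuation of $\ell$ at each step. The last assertion follows by comparison with the number of points on a proper closed subset.
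\end{proof}

\subsection{General position}

Let $\iota:T\to J_X$ be a homomorphism with finite kernel from an abelian variety of dimension $d$.

\begin{Prop}\label{P:fixed}
Let $F_1,\dots,F_r$ be admissible bundles which are pairwise non-isomorphic on every $\ell$-covering. For $X'$ in a large set and $v$ in a dense open subset of $J_{X'}$, the set
\[
\{y\in T\mid v+\iota y\in\Theta(F_j|_{X'})\text{ for all }j\}
\]
is empty if $r>d$, and is irreducible of dimension $d-r$ if $r<d$.
\end{Prop}

\begin{proof}
Apply Theorem \ref{T:trans} with $P=T$. Since $T$ is proper, $I$ is empty or normal of codimension $r$ over a neighborhood of $0\in J_{X'}$. Its generic fiber is therefore empty if $r>d$. If $r<d$, the generic fiber is an intersection of $r$ ample divisors, so it is non-empty and geometrically connected. Being normal, it is geometrically irreducible. These properties spread out.
\end{proof}

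Let $w_1,\dots,w_r\in J_X(\F)$ be distinct points of order prime to $\ell$. For $v\in J_{X'}$ and $x=(x_1,\dots,x_m)\in T^m$, put
\[
W_v(x)=\{y\in T\mid v+\iota(y+x_i)+w_j\in\Theta_{X'}\text{ for all }i,j\}.
\]

\begin{Prop}\label{P:moving}
Fix $m$ and $e$. For $X'$ in a large set and $v$ in a dense open subset of $J_{X'}$, the following hold.

(a) If $mr<d$, then for $x$ in a dense open subset of $T^m$, the preimage of $W_v(x)$ under multiplication by $p^e$ is irreducible of dimension $d-mr$.

(b) If $mr\geq d$, there is a closed subset $N\subset T$ of dimension less than $m^2$ such that $W_v(x)$ is finite whenever $x_i-x_{i'}\notin N$ for all $i<i'$.

(c) Let $r=1$ and $w_1=0$. There is $m_0$, independent of $v$, such that $W_v(x)$ is finite whenever $x$ consists of $m_0$ distinct points.
\end{Prop}

\begin{proof}
Part (a) is proved like Proposition \ref{P:fixed}, using $P=T^m\times T$, the maps $\iota(p^ey+x_i)+w_j$, and \ref{E:B}.

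For the other parts, let $\Omega$ be an algebraic closure of the function field of $J_{X'}$, and let $v\in J_{X'}(\Omega)$ be the generic point. Choose a valuation ring of $\Omega$ centered at $0$. A subvariety $V$ of a power $P$ of $T$ over $\Omega$ has a reduction $\overline V$ of the same dimension, and reduction commutes with products. Suppose that $V$ satisfies $\rho\leq R$ conditions $v+x_j(z)\in\Theta_{X'}$, and that the $x_j$ take distinct values in $J_{X'}$ at some point $z$ of $\overline V$. Then
\begin{equation}\label{Eq:dim}
\dim V\leq\dim P-\rho.
\end{equation}
Indeed, the closure of the image of $V$ in $P\times J_{X'}$ is irreducible of dimension at least $\dim V+\dim J_{X'}$. It lies in $I$ and contains $(z,0)$, so Theorem \ref{T:trans} applies. Below, $\rho$ is bounded in terms of $m,r,d$.

(b) Suppose that $x\in T^m(\Omega)$, that $W_v(x)$ contains an irreducible curve $V$, and that the reductions of the points $\iota x_i+w_j$ are distinct in $J_{X'}$. Applying \eqref{Eq:dim} to $\{x\}\times V^s\subset T^m\times T^s$ gives
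\[
s\leq md+sd-smr\leq md.
\]
This is false for $s=md+1$. Hence, if $W_v(x)$ is infinite, some difference $x_i-x_{i'}$ reduces into a fixed finite subset of $T(\F)$. Choose an effective ample divisor $S\subset T$ missing this subset.

The closed set $C_v=\{x\mid\dim W_v(x)\geq1\}$ then contains no $x$ all of whose differences lie in $S$. By properness, this also holds for $v$ in a dense open subset. Let $C$ be a component of $C_v$, let $t=\binom m2$, and let $S_1,\dots,S_t$ be the pullbacks of the class of $S$ to $C$ under the difference maps. Suppose that each of these maps has an image of dimension at least $t$. For an ample class $h$, the Khovanskii--Teissier inequality \cite[\S1.6]{La} gives
\[
(S_1\cdots S_t\cdot h^{\dim C-t})^t\geq\prod_i(S_i^t\cdot h^{\dim C-t})>0,
\]
a contradiction. So for each $C$ one of the images has dimension less than $t$. We take for $N$ the union of these images.

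(c) Put $D=\{y\mid v+\iota y\in\Theta_{X'}\}$, with $v$ generic. If $V+V'\subset D$ for two irreducible curves $V,V'$, then \eqref{Eq:dim} for $V^s\times V'^s$ gives $2s\leq2sd-s^2$. This is false for $s=2d$. Hence for each curve $V$ the set $\{x\mid V+x\subset D\}$ is finite. By \ref{E:bounded}(a,b), it has fewer than $m_0$ elements, with $m_0$ independent of $V$. This proves (c) for the generic $v$, and for fixed $m_0$ the assertion is constructible in $v$.
\end{proof}

\subsection{Two Galois actions}\label{SS:two}

From here until Subsection \ref{SS:small} we keep the assumptions of Theorem A, and we identify both groups with one group $\pi$ by means of $\varphi$. An open subgroup $\pi_Z\subset\pi$ defines coverings $Z\to X$ and $Z^*\to X^*$, and
\[
J_Z(\F)'=\Hom(\pi_Z,\F^\times)=J_{Z^*}(\F)'.
\]
These identifications commute with pullbacks and with deck transformations. We call objects attached to $X$ the \emph{first side} and those attached to $X^*$ the \emph{second side}. The hypothesis on $p$-ranks is used only through the following lemma.

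\begin{Lem}\label{L:basic}
If $w\in J_Z(\F)'$ lies on $\Theta_Z$, then $cw\in\Theta_{Z^*}$ for some unit $c$.
\end{Lem}

\begin{proof}
Let $L$ be the line bundle defined by $w$, of order $n$. For $m\mid n$, let $Z_m\to Z$ be the cyclic covering of degree $m$ defined by $L^{n/m}$. The nilpotent part of Frobenius on $H^1(Z_m,\cO)$ has dimension equal to the genus minus the $p$-rank. By M\"obius inversion, the nilpotent part of Frobenius on $\bigoplus_{c\in(\Z/n)^\times}H^1(L^c)$ has the same dimension on both sides. Now use \ref{E:B}.
\end{proof}

\begin{Emp}\label{E:gal}
Choose $q$ such that both curves, their base points, and all $\ell$-torsion points of their Jacobians are defined over $\F_q$. Then $\Gm=\Gal(\F/\F_q)$ acts on $\pi$ in two ways. Let $E\subset\Gm$ be the closed subgroup of those $\gamma$ whose two actions differ by an inner automorphism. Our aim is to show that $E$ is open.

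If the outer action of $\gamma$ on the first side equals that of $\delta$ on the second, then $\gamma=\delta\in E$. Indeed, the determinant of the action on $\pi^{ab}$ is the $g$-th power of the cyclotomic character, and this is injective on $\Gm$.

For a prime $r$, let $\Gm_r\subset\Gm$ be the Sylow subgroup. Let $\Gm^\ell=\Gal(\F/K_\infty)$ be the prime-to-$\ell$ part. On either side, $\Gm^\ell$ acts trivially on the Frattini quotient of the pro-$\ell$ completion of $\pi$, hence on this completion itself. So every $\ell$-covering, its deck transformations, and the $\ell$-power torsion points of its Jacobian are defined over $K_\infty$, on both sides.
\end{Emp}

\begin{Emp}\label{E:test}
{\bf Test varieties.} Let $n>1$ be a power of $\ell$. The group $\pi$ surjects onto a free pro-$\ell$ group of rank two. So there is a Galois covering $Y\to X$ with group $(\Z/\ell)^n\rtimes\Z/n$. Let $t_0,\dots,t_{n-1}$ be the generators of $(\Z/\ell)^n$, and let $\tau$ be the cyclic shift. Let $B\subset J_Y$ be the image of
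\[
(1-t_0)\prod_{i\neq0}(1+t_i+\dots+t_i^{\ell-1}).
\]
By the Lefschetz formula, $H^1$ of a Galois covering contains the regular representation. Hence $b=\dim B$ is positive. The subvarieties $\tau^iB$ involve disjoint sets of characters of $(\Z/\ell)^n$, so the map
\[
\iota:T=B^n\to J_Y,\qquad(y_i)\mapsto\sum\tau^iy_i,
\]
has finite kernel. Put $d=nb$.

The same construction on the second side gives the same group $B(\F)'$, the same $b$, and the same map on $T(\F)'$. For large $a$ we put, using the \emph{first} side,
\[
Q=|K_a|,\qquad H_a=B(K_a)',\qquad A_a=H_a^n,\qquad A_\infty=\bigcup_aA_a.
\]
By Lemma \ref{L:tower}, we can fix $e$ such that $A_a=p^eT(K_a)$ for all large $a$.
\end{Emp}

\section{Main results}

\subsection{Counting fixed points}

Fix a test variety $T$. Let $w\in J_X(\F)$ have order prime to $\ell p$, and let $w_1,\dots,w_r$ be its $\Gm^\ell$-orbit on the first side. Assume that
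\begin{equation}\label{Eq:room}
\ell r+\ell b<d.
\end{equation}
Let $Y'\to Y$ be an $\ell$-covering and let $v\in J_{Y'}[\ell^\infty]$. Assume that Proposition \ref{P:moving}(a) holds for them on the first side, with $m=\ell$.

\begin{Lem}\label{L:count}
There is $\epsilon>0$ with the following property. For all $x\in A_{a+1}$, except for a proportion tending to zero as $a\to\infty$, there is a unit $c$ such that
\begin{equation}\label{Eq:sol}
cv+\iota(y+cx)+cw\in\Theta_{Y'^*}
\end{equation}
has at least $\epsilon Q$ solutions $y\in A_a$.
\end{Lem}

\begin{proof}
We begin on the first side. Let $\sigma$ be the Frobenius of $K_a$. The tuples $\mathbf x=(x,\sigma x,\dots,\sigma^{\ell-1}x)$ with $x\in T(K_{a+1})$ are the fixed points on $T^\ell$ of Frobenius twisted by a cyclic shift. Only $O(Q^{\ell d-1})$ of them lie in a given proper closed subset. Since $A_{a+1}$ has bounded index in $T(K_{a+1})$, we may assume that $\mathbf x$ lies in the open set of Proposition \ref{P:moving}(a).

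For large $a$, the set $W_v(\mathbf x)$ is defined over $K_a$. Apply the Lang--Weil estimate to its preimage under $p^e$. We obtain at least $\epsilon_1Q^{d-\ell r}$ elements $y\in A_a$ with $v+\iota(y+x)+w\in\Theta_{Y'}$, where $\epsilon_1>0$ is a constant.

For each of them, Lemma \ref{L:basic} gives a unit $c$ such that $cy$ solves \eqref{Eq:sol}. All the points involved are killed by a fixed multiple of $|H_{a+1}|=O(Q^{\ell b})$. So there are only $O(Q^{\ell b})$ essentially different $c$, and the assertion follows from \eqref{Eq:room}.
\end{proof}

\begin{Prop}\label{P:large}
Take $n=\ell^3$ in \ref{E:test}. For all but finitely many primes $\lambda$, the group $\Gm_\lambda$ fixes $A_\infty$ pointwise on the second side.
\end{Prop}

\begin{proof}
Take $w=0$, so that \eqref{Eq:room} holds. By Corollary \ref{C:boxall}(a), we can choose $Y'$ and $v$ as above so that, in addition, every $cv$ satisfies Proposition \ref{P:moving}(c) on the second side.

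From now on we use the second action. Let $\Gm'\subset\Gm$ be an open subgroup over whose fixed field the coverings $Y'^*\to Y^*\to X^*$, the deck transformations of $Y^*$, and $v$ are defined. Let $\Dt_a\subset\Gm'$ be the pointwise stabilizer of $A_a$.

The solutions of \eqref{Eq:sol} do not change when $x$ is replaced by a $\Dt_a$-conjugate. If $x$ has $m_0$ distinct conjugates, their number is therefore bounded. By Lemma \ref{L:count}, for large $a$ more than half of the elements of $A_{a+1}$ have fewer than $m_0$ conjugates. These elements generate $A_{a+1}$, so $[\Dt_a:\Dt_{a+1}]$ divides $m_0!$. Thus only finitely many primes divide the indices $[\Gm:\Dt_a]$.
\end{proof}

\subsection{From one test variety to all coverings}

\begin{Prop}\label{P:all}
Let $T$ be a test variety of dimension $d$. Let $\Dt\subset\Gm^\ell$ be a closed subgroup which fixes $A_\infty$ pointwise on the second side. Then $\delta^{d!}\in E$ for all $\delta\in\Dt$.
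\end{Prop}

We first treat points of Jacobians.

\begin{Lem}\label{L:all}
In this situation, let $\pi_Z\subset\pi_Y$ be a characteristic open subgroup of $\pi$, and put $G=\pi/\pi_Z$. Let $\xi\in J_Z(K_\infty)$ have order prime to $\ell p$ and trivial stabilizer in $G$. Then $\delta^{d!}\xi\in G\xi$ on the second side, for all $\delta\in\Dt$.
\end{Lem}

\begin{proof}
Let $Z_0\to X$ be the maximal $\ell$-covering dominated by $Z$. It dominates $Y$, and the group $G_0$ of $f:Z\to Z_0$ has no non-trivial quotient of $\ell$-power order. So for every $\ell$-covering $Z_0'\to Z_0$, the curve $Z'=Z\times_{Z_0}Z_0'$ is connected.

Put $F(\xi)=f_*(\cB\otimes\xi)$. Its pullback to $Z'$ is $\bigoplus_{g\in G_0}\cB\otimes g\xi$. The summands are stable and pairwise non-isomorphic, because $\xi$ has order prime to $\ell$, and $G_0$ permutes them transitively. Hence $F(\xi)$ is admissible, and its pullback to $Z_0'$ determines the orbit $G_0\xi$. Moreover, $x\in\Theta(F(\xi)|_{Z_0'})$ if and only if $x+\xi\in\Theta_{Z'}$. The same statements hold on the second side.

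Suppose that $\xi$ has $\Dt$-conjugates $\xi_0,\dots,\xi_d$ on the second side which lie in distinct $G_0$-orbits. By Proposition \ref{P:fixed} and Corollary \ref{C:boxall}(a), there are $Z_0'$ and $v\in J_{Z_0'}[\ell^\infty]$ such that:

(i) the set of $y\in T$ with $v+\iota(p^ey)+\xi\in\Theta_{Z'}$ is irreducible;

(ii) for no unit $c$ is there a point $y$ on the second side with $cv+\iota y+c\xi_j\in\Theta_{Z'^*}$ for all $j$.

The set in (i) is defined over $K_\infty$, so it has a $K_\infty$-point by Lang--Weil. By Lemma \ref{L:basic}, we get $y\in A_\infty$ and a unit $c$ with $cv+\iota y+c\xi\in\Theta_{Z'^*}$. The group $\Dt$ preserves $Z'^*$ and fixes $v$ and $y$. Applying it, we contradict (ii). So the orbit $G_0\xi$ has at most $d$ conjugates.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:all}]
Let $N\subset\pi_Y$ be a characteristic open subgroup of $\pi$, and put $G=\pi/N$. We first construct an open subgroup $M\subset N$ such that every automorphism of $\pi$ preserving $M$ acts trivially on $G$.

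Choose distinct primes $\lambda_g\neq p$, for $g\in G$, with $\lambda_g\equiv1\pmod{|G|}$. The $G$-module $\Hom(N,\Z/\lambda_g)$ contains the regular representation. It therefore contains a line, spanned by some $\nu_g$, whose stabilizer is $\langle g\rangle$ and on which $\langle g\rangle$ acts faithfully. Put $M=\bigcap_g\ker\nu_g$. An automorphism $\alpha$ preserving $M$ preserves each of these lines. Then $\alpha(g)$ acts on $\nu_g$ by the same scalar as $g$, so $\alpha(g)=g$ in $G$.

The group $N/M$ is cyclic, say of order $m$. Let $N/\pi_Z$ be the maximal abelian quotient of $N$ killed by $m$. For each subgroup $M'\supset\pi_Z$ of $N$ with cyclic quotient, let $e_{M'}\in\Z[1/m][N/\pi_Z]$ be the idempotent of the characters with kernel $M'$.

The idempotent $e_M$ cuts out a non-zero abelian subvariety of $J_Z$. It is defined over the finite extension $K'/K_\infty$ corresponding to the stabilizer of $M$ in $\Gm^\ell$, on the first side. By Lemma \ref{L:tower}, it has a non-zero $K'$-point of order prime to $\ell pm$. Let $\xi'\in J_Z(K_\infty)$ be the trace of this point. Then $e_{M'}\xi'\neq0$ exactly when $M'$ lies in the $\Gm^\ell$-orbit of $M$.

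By Lemma \ref{L:tower} again, there is $\xi''\in J_Z(K_\infty)$ with trivial stabilizer in $\pi/\pi_Z$, whose order is prime to $\ell p$ and to the order of $\xi'$. Apply Lemma \ref{L:all} to $\xi'+\xi''$. We obtain an automorphism $\alpha$ of $\pi$, equal to the second action of $\delta^{d!}$ up to an inner automorphism, which sends the character $\xi'$ to a unit multiple of itself. Hence $\alpha(M)=\gamma(M)$ for some $\gamma\in\Gm^\ell$ acting on the first side, and so $\alpha$ and $\gamma$ agree on $G$.

As $\pi$ is finitely generated, the subgroups $N$ are cofinal. By compactness, the second outer action of $\delta^{d!}$ equals the first outer action of some $\gamma$. We conclude by \ref{E:gal}.
\end{proof}

Propositions \ref{P:large} and \ref{P:all} give the following.

\begin{Cor}\label{C:large}
We have $\Gm_\lambda\subset E$ for all but finitely many primes $\lambda$.
\end{Cor}

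\subsection{The remaining primes}\label{SS:small}

Corollary \ref{C:large} provides points $w$ with many conjugates on both sides. Using such a point makes the count in Lemma \ref{L:count} sharp enough to treat all primes.

\begin{Thm}\label{T:open}
The subgroup $E$ is open in $\Gm$.
\end{Thm}

\begin{proof}
We choose $\ell$ anew, so that $\Gm_\ell\subset E$, and enlarge $q$ as required in \ref{E:gal}. Take a test variety with $n>4\ell^2$ large. By Corollary \ref{C:large} and the prime number theorem, there is a prime $r\neq\ell$ with $\Gm_r\subset E$ and
\[
\ell r+\ell b<d\leq2\ell r.
\]
Indeed, $r$ must lie in an interval whose endpoints tend to infinity with $n$ and have ratio $2(1-\ell/n)$.

Comparing orders by Lemma \ref{L:tower}, we find $w\in J_X(\F_{q^r}K_\infty)$ of order prime to $\ell p$ which is not defined over $K_\infty$. Its conjugates $w_1,\dots,w_r$ over $K_\infty$ form one $\Gm_r$-orbit, on both sides.

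Choose $Y'$ and $v$ as in Lemma \ref{L:count}. We require in addition that Proposition \ref{P:moving}(b) holds on the second side, with $m=2\ell$, for $cv$ and $cw_1,\dots,cw_r$, for all units $c$. This is possible by Corollary \ref{C:boxall}(a), as there are finitely many tuples $(cw_j)$. Let $N$ be the union of the finitely many resulting closed sets, so that $\dim N<4\ell^2$.

Let $\Gm'$ be as in the proof of Proposition \ref{P:large}, and small enough to fix every $w_j$. Let $\Dt_a$ be the pointwise stabilizer of $A_a$, on the second side, in the prime-to-$\ell r$ part of $\Gm'$. It suffices to prove that $\Dt_a=\Dt_{a+1}$ for large $a$. For then Proposition \ref{P:all} shows that $E$ contains an open subgroup of the prime-to-$\ell r$ part of $\Gm$, and $E$ also contains $\Gm_\ell\Gm_r$.

Let $\sigma\in\Gm_\ell$ be the $\ell$-component of the Frobenius of $K_a$. We claim that for large $a$ the two actions of $\sigma$, and those of $\Gm_r$, agree on $J_Y(\F)'$. The group $\pi$ is center-free \cite[Prop.~1.11]{Ta1}. So the two actions of $\gamma\in E$ differ by conjugation by a unique $g_\gamma\in\pi$, which depends continuously on $\gamma$. This gives $g_\sigma\in\pi_Y$ for large $a$. On $\Gm_r$, the map $\gamma\mapsto g_\gamma\pi_Y$ is a homomorphism to an $\ell$-group, so it is trivial. The claim follows. In particular, $\Gm_r$ fixes $A_\infty$, and the fixed points of $\sigma$ on $H_{a+1}$ form $H_a$.

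From now on we use the second action. Suppose that for arbitrarily large $a$ there is $u\in\Dt_a\smallsetminus\Dt_{a+1}$. Let $\gamma_1,\dots,\gamma_{2\ell}$ be the elements $\sigma^j$ and $\sigma^ju$ with $0\leq j<\ell$. For $i\neq i'$, the group
\[
H=(\gamma_i-\gamma_{i'})H_{a+1}
\]
is a quotient of $H_{a+1}/H_a$.

We claim that $H$ is not an $\ell$-group. If $\gamma_i^{-1}\gamma_{i'}=\sigma^j$ with $0<|j|<\ell$, then $H\cong H_{a+1}/H_a$, and the claim follows from Lemma \ref{L:tower}. Otherwise $u$ lies in the closed subgroup generated by $\gamma_i^{-1}\gamma_{i'}$. Now $u$ moves an element of $H_{a+1}$ and fixes all $\ell$-power torsion, which gives the claim.

By Lemma \ref{L:tower}, the smallest prime other than $\ell$ dividing $|H_{a+1}/H_a|$ tends to infinity with $a$. Therefore $|H|\to\infty$. By \ref{E:bounded}(c), the set $N\cap H^n$ has $O(|H|^{4\ell^2-1})$ elements, and each of them has at most $|H|$ multiples. So the proportion of $x\in A_{a+1}$ with $c(\gamma_i-\gamma_{i'})x\in N$ for some unit $c$ is $O(|H|^{4\ell^2-n})$. This tends to zero.

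We can thus choose $x$ and $c$ as in Lemma \ref{L:count} such that no difference $c\gamma_ix-c\gamma_{i'}x$ lies in $N$. Apply the elements of $\gamma_i\Gm_r$ to \eqref{Eq:sol}. Every solution $y\in A_a$ then satisfies
\[
cv+\iota(y+c\gamma_ix)+cw_j\in\Theta_{Y'^*}\qquad\text{for all }i,j.
\]
By Proposition \ref{P:moving}(b), these $2\ell r$ equations define a finite set, whose size is bounded by \ref{E:bounded}(a). For large $a$ this contradicts Lemma \ref{L:count}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Enlarging $q$, we may assume that $E=\Gm$. Since $\pi$ is center-free, $\varphi$ extends to an isomorphism $\pi(X)\rtimes\Gm\to\pi(X^*)\rtimes\Gm$. By \cite[Thm.~1]{ST}, every isomorphism between geometrically prime-to-$p$ fundamental groups of proper hyperbolic curves over finite fields is induced by an isomorphism of the corresponding universal pro-coverings, as schemes. Dividing by $\pi$, we obtain an isomorphism $X\to X^*$ which induces $\varphi$.

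For uniqueness, let $f$ be an automorphism of the scheme $X$ acting trivially on $\pi^{ab}$. Then $f$ acts trivially on $H^2(X,\Z/m)$ for all $m$ prime to $p$. So it fixes all roots of unity, and is $\F$-linear. It acts trivially on $J_X$, hence is the identity.
\end{proof}

\subsection{Isogeny classes and fundamental groups}\label{SS:appl}

\begin{proof}[Proof of Theorem B]
Extend both curves to smooth proper curves over $S=\operatorname{Spec}A$. Here $A\subset k$ is a normal subring, finitely generated over $\Z$ in case (a) and over $\F$ in case (b). Shrinking $S$, we may assume that the scheme of isomorphisms between the two curves is finite \'etale over $S$. All coverings and isogenies are defined over the algebraic closure of the fraction field of $A$, so we may take $k$ to be this field.

Let $s$ be a maximal ideal of the integral closure of $A$ in $k$. Its residue field is an algebraic closure $\F$ of some $\F_p$. By Grothendieck's specialization theorem, coverings with Galois closure of degree prime to $p$ have good reduction at $s$, and $\varphi$ induces an isomorphism $\varphi_s:\pi(X_s)\to\pi(X_s^*)$. Isogenies specialize, so $\varphi_s$ preserves $p$-ranks. By Theorem A, it comes from an isomorphism of schemes $f_s:X_s\to X_s^*$. Thus $f_s$ identifies $X_s^*$ with the conjugate of $X_s$ by some $\gamma_s\in\Gal(\F/\F_p)$.

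For $m$ invertible in $k$, we have $H^2(\pi(X),\mu_m)=\Z/m$, and likewise for $X^*$. So $\varphi$ has a degree $u\in\varprojlim(\Z/m)^\times$. Replacing $u$ by its inverse if necessary, the prime-to-$p$ part of $u$ is the cyclotomic character of $\gamma_s$, for every $s$.

(a) Given $m$, choose $s$ with $p\equiv1\pmod m$. Then $\gamma_s$ fixes $\mu_m$, so $u\equiv1\pmod m$. Hence $u=1$, and every $f_s$ is $\F$-linear. Therefore $f_s$ lifts to one of the finitely many $k$-isomorphisms $f:X\to X^*$. Some $f$ occurs for infinitely many $p$. Then $f_*^{-1}\varphi$ is inner on every finite characteristic quotient of $\pi(X)$, hence is inner. Uniqueness follows as in Theorem A.

(b) Here $\gamma_s=\gamma$ is independent of $s$. The moduli maps $\mu,\mu^*:S\to M_g$ satisfy $\mu^*(s)=\gamma\mu(s)$ for all $s\in S(\F)$. If $\mu$ is constant, we are in the second case of the theorem.

Otherwise, choose a rational function on $M_g$, defined over $\F_p$, which is not constant along the image of some curve in $S$. Evaluating it at $\mu(s)$ and $\mu^*(s)$ shows that the graph of $\gamma$ is not dense in $\mathbb G_m^2$. This graph is a subgroup, so there are non-zero integers $i,j$ with $\gamma(x)^j=x^i$ for all $x\in\F^\times$. Thus the unit $u$ is a rational number, and $u=\pm p^n$. Since $\Gal(\F/\F_p)$ is torsion-free, the sign is $+$, and $\gamma$ is the $n$-th power of Frobenius. The equality $\mu^*=\gamma\mu$ then holds at the generic point, which gives $X^*\cong X^{(p^n)}$.
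\end{proof}

\begin{Cor}\label{C:full}
Let $X,X^*$ be smooth projective connected curves of genus at least two over $\F$. Every isomorphism $\varphi:\pi_1(X)\to\pi_1(X^*)$ is induced, up to an inner automorphism, by a unique isomorphism of schemes.
\end{Cor}

\begin{proof}
Let $N\subset\pi_1(X)$ be an open normal subgroup, and let $Z,Z^*$ be the coverings defined by $N$ and $\varphi(N)$. The $p$-rank of any covering is determined by its full fundamental group. So Theorem A gives an isomorphism $f_Z:Z\to Z^*$ inducing $\varphi$ on $\pi(Z)$. By uniqueness, $f_Z$ is compatible with deck transformations, and descends to $f:X\to X^*$.

After composing with an inner automorphism, $f_*^{-1}\varphi$ is trivial on $\pi_1(X)/N$ and on $\pi(Z)$. As $\pi(Z)$ is center-free, it is trivial on $\pi_1(X)/\ker(N\to\pi(Z))$, and in particular on $\pi(X)$. Hence $f$ does not depend on $N$, and $f_*^{-1}\varphi$ is inner.
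\end{proof}

\section{Generic vanishing}\label{S:gv}

Raynaud \cite{Ra1} found semistable bundles of slope $g-1$ without a theta divisor. We show that this cannot persist on all $\ell$-coverings.

\subsection{Integrality}

For a bundle $F$ on $X$ and an $\ell$-covering $X'\to X$, put
\[
h(F,X')=\frac{1}{\deg(X'/X)}\min_{x\in J_{X'}}h^0(X',F\otimes x).
\]
Suppose that $X''\to X'$ is the cyclic covering defined by a finite subgroup $\La\subset J_{X'}$. Then
\begin{equation}\label{Eq:sum}
H^i(X'',F\otimes x)=\bigoplus_{\chi\in\La}H^i(X',F\otimes(x+\chi)),\qquad x\in J_{X'}.
\end{equation}
Hence $h(F,X')$ does not increase along towers of $\ell$-coverings.

\begin{Lem}\label{L:int}
If $X'\to X$ is Galois, then $h(F,X')$ is an integer.
\end{Lem}

\begin{proof}
The Galois group $G$ acts freely on $P=\Pic^1(X')$. Indeed, a line bundle fixed by a cyclic subgroup descends to the quotient curve, so its degree is divisible by the order of that subgroup. The embedding $i:X'\to P$ is $G$-equivariant.

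Choose an origin in $P$, and let $\Psi:D^b(P)\to D^b(J_{X'})$ be the Fourier--Mukai equivalence \cite{Mu}. Transport the standard $t$-structure to $D^b(P)$ by $\Psi^{-1}$. It is preserved by all automorphisms of the variety $P$, since translations become twists by line bundles. Therefore $C=\Psi^{-1}\mathcal H^1\Psi(i_*F)$ inherits isomorphisms $g^*C\cong C$ satisfying the cocycle condition.

The cohomology sheaves of $C$ then descend to $P/G$, so $|G|$ divides $\chi(P,C)$. But $\chi(P,C)$ is the rank of $\Psi(C)$, which is the generic value of $h^1(X',F\otimes x)$. Since $|G|$ also divides $\chi(X',F)$, the lemma follows.
\end{proof}

\subsection{Existence of theta divisors}

The next proof adapts the deformation argument of Faltings \cite{Fa}.

\begin{Prop}\label{P:gv}
If all subbundles of $F$ have slope at most $g-1$, then $h(F,X')=0$ for some $\ell$-covering $X'$.
\end{Prop}

\begin{proof}
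We use induction on the rank. By Lemma \ref{L:int}, the function $h(F,\cdot)$ attains its minimum $h$ on some Galois covering, and hence on all $\ell$-coverings of it. Suppose that $h>0$.

For $X'$ with $h(F,X')=h$, let $U\subset J_{X'}$ be the open set where $h^0(F\otimes x)$ is minimal. Let $F'\subset F|_{X'}$ be the smallest subbundle with $H^0(F'\otimes x)=H^0(F\otimes x)$ for all $x\in U$. By \eqref{Eq:sum}, a general point of $U$ pulls back into the corresponding open set for any cyclic $\ell$-covering. So $F'$ can only grow along towers.

Choose a Galois $X'$ for which $F'$ has maximal rank. Then $F'$ descends to $X$, and $h(F',X'')=h$ for all $\ell$-coverings $X''\to X'$. By induction, $F'=F$.

Since $\chi(F)\leq0$, we have $H^1(F\otimes x')\neq0$ for $x'\in U$. So there is a non-zero map $F\otimes x'\to\omega_{X'}$. As $F'=F$, the product
\[
H^0(F\otimes x)\otimes\Hom(F\otimes x',\omega_{X'})\to H^0(\omega_{X'}\otimes(x-x'))
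\]
is non-zero for some $(x,x')\in U^2$, hence on a dense open subset. By duality, there are $\delta\in J_{X'}[\ell^\infty]$ and $\eta\in H^1(X',\delta)$ such that
\[
\eta:H^0(F\otimes x)\to H^1(F\otimes(x+\delta))
\]
is non-zero for general $x$.

Let $X''\to X'$ be defined by $\delta$, and view $\eta$ as a tangent vector to $J_{X''}$. For general $x\in J_{X'}$, the cup product with $\eta$ on $H^0(X'',F\otimes x)$ is non-zero. Thus $h^0$ drops when $x$ moves in the direction $\eta$. This gives $h(F,X'')<h$, a contradiction.
\end{proof}

\section{Transversality of theta divisors}\label{S:trans}

We now prove Theorem \ref{T:trans}. The idea is that the Taylor expansion of a local equation of a theta divisor on a large cyclic covering contains many monomials in disjoint sets of variables.

\subsection{Reductions}

It suffices to treat the fiber of $I$ over $z$. Indeed, if this fiber is normal of codimension $r$ at $0$, then $I\to P$ is flat at $(z,0)$, and $I$ is normal there. We therefore let $F_1,\dots,F_r$ be twists of members of $\cF$ which are pairwise non-isomorphic on $X'$, and put $I=\bigcap_j\Theta(F_j|_{X'})$.

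Call a prime divisor \emph{linear} if it is a translate of an abelian subvariety.

\begin{Lem}\label{L:linear}
For each $n$ there is $g_0$ with the following property. For every curve $X$ there is an abelian subvariety $A_0\subset J_X$ of codimension at most $g_0$ which stabilizes all linear components of theta divisors of bundles of rank at most $n$.
\end{Lem}

\begin{proof}
Such a component $D\subset\Theta(F)$ is a fiber of a map $J_X\to C$ onto an elliptic curve. Let $e$ be the degree of the induced map $X\to C$. The dual curve $C\subset J_X$ satisfies $D\cdot C=e^2$ and $\Theta(F)\cdot C\leq ne$. Effective divisors on $J_X$ are nef, so $e\leq n$.

The compositum of all elliptic subfields of index at most $n$ in $\F(X)$ is generated by at most $n$ of them. By Castelnuovo's inequality, its genus is bounded in terms of $n$. All the maps $J_X\to C$ factor through the Jacobian of this compositum.
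\end{proof}

Let $n$ be the largest rank in $\cF$. By Proposition \ref{P:gv}, there is an $\ell$-covering $X_0$ of genus greater than $g_0+R+1$ on which all members of $\cF$ have theta divisors. The same holds on each $\ell$-covering $X_1$ of $X_0$. Replace $X$ by $X_1$ and put $J=J_X$. Let $\La\cong\Q_\ell/\Z_\ell$ be dense in $J$, and let $X'$ be defined by $\La_m=\La[\ell^m]$. We must prove the assertion for large $m$. Below, \emph{bounded} means bounded in terms of $X,\cF,R,\La$, independently of $m$.

\begin{Prop}\label{P:generic}
For large $m$ the following holds. Let $V\subset J$ be an irreducible closed subset of dimension greater than $g_0$, and let $L\in J(\Omega)$ be its geometric generic point. Then $I$ is empty or normal of codimension $r$ near the pullback of $L$.
\end{Prop}

This implies the theorem. The locus where $I$ fails to be normal of codimension $r$ is closed, and each of its components has codimension at most $r+1$ in $J_{X'}$. Indeed, away from the components of excess dimension, $I$ is a local complete intersection, and Serre's criterion applies. If this locus contained $0$, its preimage in $J$ would have a component of dimension greater than $g_0$, contrary to the proposition.

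\subsection{The local matrix}

We work over $\Omega$. Put $F_{j,\chi}=F_j\otimes(L+\chi)$ for $\chi\in\La_m$. These bundles are stable. They are pairwise non-isomorphic, because the $F_j|_{X'}$ are simple and pairwise non-isomorphic. Set
\[
\bF=\bigoplus_{j,\chi}F_{j,\chi}\otimes H^0(F_{j,\chi})^\vee,
\]
and let $s\in H^0(\bF)$ be the tautological section. The bundle $\bF$ has a theta divisor. By Corollary \ref{C:boxall}(b), its rank and the size of $\Sigma=\La_m\cap\Theta(\bF)$ are bounded.

We may assume that $L$ pulls back to a point of $I$. On a neighborhood $U\subset J_{X'}$ of this point, the cohomology of the twists of the $F_j$ is computed by a morphism
\[
M:U\to\cM=\bigoplus_j\Hom\big(H^0(X',F_j\otimes L),H^1(X',F_j\otimes L)\big)
\]
with $M(L)=0$. The scheme $I\cap U$ is the preimage of the product of the $r$ determinantal hypersurfaces, and this product is normal. By \eqref{Eq:sum} and Serre duality,
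\[
\cM^\vee=\bigoplus_{\delta\in\Sigma}\Hom(\bF\otimes\delta,\omega_X).
\]
In particular, $\dim\cM$ is bounded. Fix a bounded $N\geq\dim\cM+R+2$.

\begin{Prop}\label{P:crit}
For large $m$ and every non-zero $\lambda\in\cM^\vee$, the critical locus of $\lambda\circ M$ has codimension at least $N$ near $L$.
\end{Prop}

This implies Proposition \ref{P:generic}. Letting $\lambda$ vary in $\mathbb P(\cM^\vee)$, we see that near $L$ the morphism $M$ is smooth outside a closed subset of codimension at least $R+2$. Every component of $I$ has codimension at most $r$. So $I$ is a local complete intersection of codimension $r$ which is regular in codimension one, and is therefore normal.

For the rest of the section fix $\lambda$, and fix $\delta\in\Sigma$ such that the component $\lambda_\delta:\bF\otimes\delta\to\omega_X$ is non-zero.

\subsection{Iterated kernels}

Let $\psi\in J\smallsetminus\Theta(\bF)$ and $a\in X$. Each simple polar part at $a$ belongs to a unique section of $(\bF\otimes\psi)(a)$. Evaluating this section at $a'\neq a$ gives a linear map
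\[
S_\psi(a',a):(\bF\otimes\psi)(a)|_a\to(\bF\otimes\psi)|_{a'}.
\]
Let $a_1,\dots,a_k$ be distinct points, and let $\delta_1,\dots,\delta_k\in J$ have sum $\delta$. Let $\eta_i$ be a non-zero simple polar part of the line bundle $\delta_i$ at $a_i$. Put $\psi_i=\delta_1+\dots+\delta_i$, and define
\[
f=\operatorname{Res}_{a_k}\lambda_\delta\,\eta_k\,S_{\psi_{k-1}}(a_k,a_{k-1})\,\eta_{k-1}\cdots S_{\psi_1}(a_2,a_1)\,\eta_1\,s(a_1).
\]
For a permutation $\sigma$, let $f_\sigma$ be obtained by permuting the triples $(a_i,\delta_i,\eta_i)$. Put $\Phi=\sum_\sigma f_\sigma$.

These expressions are multilinear in the $\eta_i$. For fixed $a_i$ they are thus rational sections of one algebraically trivial line bundle on $J^{k-1}$, with coordinates $\psi_1,\dots,\psi_{k-1}$.

\begin{Lem}\label{L:gen}
There is $k\leq\rk\bF$ such that $f\neq0$ for general $a_1,\dots,a_k$.
\end{Lem}

\begin{proof}
Let $G_0\subset\bF$ be the line subbundle spanned by $s$. Let $G_{i+1}\supset G_i$ be the smallest subbundle such that all $S_\psi(a',a)$ carry $G_i$ into $G_{i+1}$. It is enough to impose this for general $\psi,a,a'$. The sequence stabilizes at a subbundle $G$ after fewer than $\rk\bF$ steps.

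For $\psi\notin\Theta(\bF)$ we have $H^0(G\otimes\psi)=0$, and every simple polar part of $G\otimes\psi$ belongs to a global section. By duality, every map $G\otimes\psi\to\omega_X$ vanishes at every point. Hence $\chi(G)=0$.

Since the $F_{j,\chi}$ are stable and pairwise non-isomorphic, $G=\bigoplus F_{j,\chi}\otimes U_{j,\chi}$ for some subspaces $U_{j,\chi}\subset H^0(F_{j,\chi})^\vee$. As $G$ contains the tautological section, $G=\bF$. Take the least $k$ such that $\lambda_\delta$ does not vanish on $G_{k-1}$.
\end{proof}

\begin{Lem}\label{L:sym}
For this $k$ and general $a_1,\dots,a_k$, we have $\Phi\neq0$.
\end{Lem}

\begin{proof}
We may assume that $k\geq2$. We will find a pole of $f$ which no other $f_\sigma$ can cancel. Call a component $D$ of $\Theta(\bF)$ \emph{bad} if it is linear, or if $\delta-D$ is also a component. Otherwise call it \emph{good}.

Every component has the form $D_0-L$ with $D_0$ defined over $\F$. A relation $\delta-(D_0-L)=D_0'-L$ at the generic point $L$ of $V$ holds at all points of $V$. It implies that $D_0$ is stable under the abelian subvariety $A_V$ generated by $V-V$. Let $A$ be the identity component of $A_V\cap A_0$. Then $A$ stabilizes every bad component, and $A\neq0$ because $\dim V>g_0$.

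The matrix entries of $S_\psi(a',a)$ are rational sections of the algebraically trivial line bundle on $J$ corresponding to $a'-a$. They are regular off $\Theta(\bF)$. For general $a,a'$ this line bundle is non-trivial on $A$, so it has no non-zero regular section on any coset of $A$. Consequently, each non-zero linear combination of the entries has a pole along a good component.

Now $f$ is a sum of products of such entries, with one factor for each variable $\psi_i$. Hence there are good components $D_1,\dots,D_{k-1}$ such that the polar part of $f$ is non-zero in $\bigotimes_i\Omega(J)/\cO_{J,D_i}$. Let $\cO$ be the local ring of $J^{k-1}$ at the generic point of $\prod D_i$, and let $t_i$ be a local equation of $\psi_i\in D_i$. The above tensor product is filtered by copies of the domain $\bigotimes_i\Omega(D_i)$, so it injects into its localization. Thus, in a local trivialization,
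\begin{equation}\label{Eq:polar}
f\notin\sum_i\cO\Big[\prod_{j\neq i}t_j^{-1}\Big].
\end{equation}

It remains to show that $f_\sigma$ lies in the right-hand side of \eqref{Eq:polar} for $\sigma\neq1$. The poles of $f_\sigma$ lie where $\delta_C=\sum_{i\in C}\delta_i$ belongs to $\Theta(\bF)$, for one of the sets $C=\sigma\{1,\dots,i\}$ with $1\leq i<k$. There are three cases.

If $C=\{1,\dots,i\}$, we get a pole along $t_i=0$.

If $C=\{i+1,\dots,k\}$, then $\delta_C=\delta-\psi_i$ maps $\prod D_j$ onto $\delta-D_i$. This is not contained in $\Theta(\bF)$, since $D_i$ is good.

Otherwise $\delta_C$ is, up to a constant, a signed sum of at least two of the $\psi_i$. It then maps $\prod D_j$ onto $J$. Indeed, if $D\pm D'\neq J$ for prime divisors $D,D'$, then $D$ is stable under $D'-D'$, hence is linear.

So only the first case gives poles in $\operatorname{Spec}\cO$. For $\sigma\neq1$ there is $i$ with $\sigma\{1,\dots,i\}\neq\{1,\dots,i\}$, and then $f_\sigma$ has no pole along $t_i=0$.
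\end{proof}

\subsection{Proof of Proposition \ref{P:crit}}

\begin{Emp}
{\bf Choice of directions.} Assume that $k\geq2$. Choose distinct general points $a_{\beta i}\in X$ for $1\leq\beta\leq N$ and $1\leq i\leq k$. We claim that for large $m$ there are $\delta_{\beta i}\in\La_m$ with the following properties.

(i) For each $\beta$ we have $\sum_i\delta_{\beta i}=\delta$, and $\Phi$ is non-zero at $(a_{\beta i},\delta_{\beta i})_i$.

(ii) Suppose that $\sum n_{\beta i}\delta_{\beta i}\in\Sigma$, where $n_{\beta i}\geq0$ and $1\leq\sum n_{\beta i}\leq k$. Then for some $\beta$ we have $n_{\beta1}=\dots=n_{\beta k}=1$.

We choose the blocks $(\delta_{\beta i})_i$ one at a time. By Cramer's rule, the poles of $\Phi$ are bounded by the sum of the pullbacks of $\Theta(\bF)$ under the maps $\delta_C$. So its zeros and poles have bounded degree. Condition (ii) excludes a bounded number of fibers of non-constant maps $J^{k-1}\to J$ given by bounded integer coefficients.

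Thus each block has to avoid a hypersurface of bounded degree in $J^{k-1}$. Since $\La^{k-1}$ is dense, no such hypersurface contains $\La_m^{k-1}$ once $m$ is large. The required bound on $m$ depends only on $X,\cF,R,\La$.
\end{Emp}

\begin{Emp}
{\bf Taylor expansion.} The direct image of $\cO_{X'}$ is the commutative $\La_m$-graded algebra $\bigoplus_{\chi\in\La_m}\chi$. Let $\eta_{\beta i}$ be an adele of $\delta_{\beta i}$ which is supported at $a_{\beta i}$ and has a simple pole there. Put $\eta=\sum t_{\beta i}\eta_{\beta i}$. The idele $1+\eta$ defines a deformation of $L|_{X'}$ over $\Omega[[t]]$.

The cohomology of the corresponding twist of $F_j$ is computed by the map $d_0+\eta$ from rational sections to polar parts, where $d_0$ takes polar parts. Choose a graded splitting of the complex defined by $d_0$, with partial inverse $h$, and let $\operatorname{pr}$ be the projection to $H^1$. Eliminating the acyclic part gives the matrix
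\[
\operatorname{pr}\circ(\eta-\eta h\eta+\eta h\eta h\eta-\cdots)\big|_{H^0}.
\]
The coefficient of $\prod t_{\beta i}^{n_{\beta i}}$ shifts the grading by $\sum n_{\beta i}\delta_{\beta i}$, so it vanishes unless this sum lies in $\Sigma$. By (ii), all entries vanish to order at least $k$, and the only monomials of degree $k$ are the products $\prod_it_{\beta i}$. In their coefficients $h$ is the inverse of $d_0$, and is given by the kernels $S_\psi$.

The pullback of $M$ differs from these matrices by invertible factors congruent to the identity. Hence, by (i), the pullback of $\lambda\circ M$ is
\[
\sum_{\beta=1}^Nc_\beta\,t_{\beta1}\cdots t_{\beta k}+(\text{terms of higher degree}),
\]
where $c_\beta\neq0$ is, up to sign, the value of $\Phi$ on the $\beta$-th block.

The derivatives with respect to $t_{11},\dots,t_{N1}$ have as initial forms monomials in disjoint sets of variables. So they generate an ideal of height $N$. This ideal is contained in the pullback of the ideal of the critical locus of $\lambda\circ M$. Since $U$ is smooth, codimension cannot increase under pullback, and the critical locus has codimension at least $N$ at $L$.

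If $k=1$, the same computation with one variable shows that the differential of $\lambda\circ M$ at $L$ is non-zero. This proves Proposition \ref{P:crit}, and with it Theorem \ref{T:trans}. \qed
\end{Emp}

\end{document}
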